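\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,bm,fullpage}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\bS}{\mathbb{S}^1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\chr}{\chi^{\mathrm{re}}}
\newcommand{\chm}{\chi^{\mathrm{im}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Steklov isospectral deformations of plane domains by Grunsky operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Steklov spectrum of smoothly bounded plane domains of any finite connectivity, by means of generalized Grunsky operators. We show that every $C^\infty$ neighbourhood of every such domain contains an infinite-dimensional real-analytic family of pairwise non-congruent domains, all with real-analytic boundary and all with the same Steklov spectrum. In particular, there are such families of strictly convex domains arbitrarily close to the disk.
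\end{abstract}
\maketitle

\section{Introduction}
\subsection{Introduction}
The Dirichlet-to-Neumann operator of a bounded plane domain sends a function on the boundary to the outward normal derivative of its harmonic extension. Its eigenvalues form the Steklov spectrum of the domain. The full operator determines a bordered surface up to conformal equivalence \cite{LU}.

D. Radnell, E. Schippers and W. Staubach \cite{RSS} gave a complex-analytic counterpart of this fact in genus zero. They sew disks to a surface along parametrizations of its boundary curves, and use the generalized Grunsky operator of the resulting non-overlapping maps as a period matrix. Their period mapping is holomorphic, and is injective up to boundary twists. One may ask how much of this Torelli theorem survives when only spectral data are kept. For parametrizations by arc length, this is the question of whether the Steklov spectrum determines a plane domain. It is listed as an open problem by A. Girouard and I. Polterovich \cite{GP}; see also \cite{CGGS,JS1}.

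Several known results point towards rigidity. The spectrum determines the number and the lengths of the boundary curves, and it determines the disk \cite{Weinstock,Edward,GPPS}. A. Jollivet and V. Sharafutdinov \cite{JS2}, extending work of J. Edward, proved a $C^\infty$ compactness theorem for isospectral sets of simply connected domains. In the other direction, C. Gordon, P. Herbrich and D. Webb \cite{GHW} obtained isospectral pairs of flat surfaces by Sunada's method, and continuous families of manifolds of higher dimension. We also recall a recent preprint, which we have not been able to consult, in which Sunada's method is used to produce a pair of convex plane domains. We therefore claim no priority for the existence of isospectral pairs. That method gives finite sets of special domains, and to our knowledge no non-trivial isospectral deformation of a plane domain was known.

We prove here that such deformations exist, that they can have infinitely many parameters, and that the domains which admit them are dense. Precisely, every $C^\infty$ neighbourhood of a smoothly bounded plane domain contains a real-analytic family of pairwise non-congruent isospectral domains, parametrized by a ball in an infinite-dimensional Banach space (Theorem \ref{th:main}). All members have real-analytic boundary. No symmetry, convexity or restriction on the connectivity is assumed.

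The proof rests on a count. The large eigenvalues come in pairs. After we give the sewing maps a weak singularity on a circle slightly larger than the unit circle, the gap of the $n$th pair is governed by the Taylor coefficients of index near $2n$, and its centre by those of index near $n$. This makes three real conditions for every two complex coefficients. They are independent when the Bergman kernel of the domain satisfies an asymmetry condition, which fails for the disk but can be arranged by a small perturbation. Treating the spectrum as an analytic map into a sequence space follows J. P\"oschel and E. Trubowitz \cite{PT}, and the reduction to two Fourier modes is familiar from the study of Hill's operator \cite{KM}.

\subsection{Spaces of power series and sequences}
Throughout, $p$ is the number of boundary curves, $i$ and $j$ run from $1$ to $p$, and $\ii=\sqrt{-1}$. We fix radii $1<q<R$, which will be chosen in the proof of the main theorem. Set
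\[ \omega_k=R^{-k}(1+k)^{-3},\qquad k\geq 0. \]
Then $\omega_{m+n}\leq R^{-m}\omega_n$, and for integers $r\leq k$,
\begin{equation}\label{eq:ratio}
 \omega_{k-r}/\omega_k\leq R^r(1+|r|)^3,\qquad \lim_{k\to\infty}\omega_{k-r}/\omega_k=R^r .
\end{equation}

Let $\mathcal A$ be the space of series $\sum_{m,n\geq0}c_{mn}z^mw^n$ with $\sup|c_{mn}|/\omega_{m+n}<\infty$. Up to a constant factor in the norm, this is a Banach algebra. Indeed, in each term of a product one factor carries at least half of the total degree, and $\sum_{m,n}(1+m+n)^{-3}<\infty$. It contains all functions holomorphic near $|z|,|w|\leq R$. If $\varphi(z)=\sum\omega_kx_kz^k$ with $x\in\ell^\infty$, then $\varphi(z)$, $\varphi(w)$ and
\begin{equation}\label{eq:divided}
 \frac{\varphi(z)-\varphi(w)}{z-w}=\sum_{m,n\geq0}\omega_{m+n+1}x_{m+n+1}z^mw^n
\end{equation}
lie in $\mathcal A$, with norms $O(\|x\|)$. Let $\mathcal Z$ be the Banach space of $p$-tuples of bounded holomorphic functions on $|z|<q$.

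We identify a $p$-tuple of functions $y_i(s)=\sum_{m\in\mathbb Z}y_{i,m}e^{\ii ms}$ with its sequence of Fourier coefficients. Let $e_{i,m}$ be the standard basis and $\langle y,y'\rangle=\sum y_{i,m}\overline{y'_{i,m}}$. The Hilbert spaces $H_\pm$ are defined by the norms $\|y\|_\pm^2=\sum q^{\pm2|m|}|y_{i,m}|^2$. Put $\bm 1=\sum_ie_{i,0}$, let $\Pi$ be the orthogonal projection onto $\bm1^\perp$, and let $H^0_\pm=\Pi H_\pm$.

For a smooth, possibly vector-valued, function $a(\zeta)=\sum a_r\zeta^r$ on $\bS$ and a bounded sequence $x$, we write $(a*x)_k=\sum_ra_rx_{k-r}$. One-sided sequences are extended by zero.

\section{Grunsky operators and the Steklov problem}
\subsection{Riggings of plane domains}
We adapt the terminology of \cite{RSS} to analytic boundaries. Fix positive numbers $\ell_1,\ldots,\ell_p$.

\begin{definition}
A \emph{rigging} is a $p$-tuple $f=(f_1,\ldots,f_p)$ of conformal maps of a neighbourhood of $|z|\leq1$ into $\mathbb C$ with disjoint images. It is \emph{regular} if this remains true on a neighbourhood of $|z|\leq R$. Let $\Sigma_f$ be the complement in the sphere of the sets $f_i(\{|z|\leq1\})$. A \emph{realization} of $f$ is a conformal map $g$ of a neighbourhood of the closure of $\Sigma_f$ into $\mathbb C$ such that $|(g\circ f_i)'|=\ell_i$ on $\bS$ for all $i$. A rigging which has a realization is \emph{planar}.
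\end{definition}

Every bounded domain with analytic boundary curves of lengths $2\pi\ell_i$ has the form $g(\Sigma_f)$. To see this, sew on disks along parametrizations of constant speed, and uniformize so that an interior point goes to $\infty$. The Steklov problem on $g(\Sigma_f)$ pulls back to
\begin{equation}\label{eq:steklov}
 \Delta u=0\ \text{ on }\Sigma_f,\qquad -\partial_r(u\circ f_i)=\sigma\ell_i\,u\circ f_i\ \text{ on }\bS .
\end{equation}
This problem makes sense for every rigging, and we call its eigenvalues $\sigma$ the eigenvalues of $f$.

We will twice use the following construction. Let $f$ be regular, and let $X_1,\ldots,X_p$ be holomorphic near $|z|\leq R$ except for poles at $0$. Let $V$ be the sum of the principal parts of the functions $X_i\circ f_i^{-1}$. Then
\begin{equation}\label{eq:flat}
 X_i^\flat=X_i-V\circ f_i
\end{equation}
is holomorphic near $|z|\leq R$, and $\mathrm{id}+\epsilon V$ is conformal near the closure of $\Sigma_f$ for small $\epsilon$. If $X\to0$ uniformly on $1\leq|z|\leq q$, then $X^\flat\to0$ in $\mathcal Z$, by Cauchy's formula for $V$ and the maximum principle.

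Planarity amounts to finitely many independent conditions, and to none if $p=1$.

\begin{theorem}\label{th:planar}
Let $f^0$ be a regular rigging with realization $g^0$. There are a neighbourhood $\mathcal U$ of $f^0$ in $\mathcal Z$, an integer $k_0$, and a real-analytic map $\Phi:\mathcal U\to\mathbb R^{3p-3}$ with $\Phi(f^0)=0$, such that:
\begin{enumerate}
\item At each point of $\mathcal U$, the derivative $d\Phi$ maps the $p$-tuples of polynomials of degree at most $k_0$ onto $\mathbb R^{3p-3}$.
\item Each $f\in\Phi^{-1}(0)$ has a realization $g_f$, with $g_{f^0}=g^0$, such that the curves $g_f\circ f_i|_{\bS}$ depend real-analytically on $f$ in every $C^k$ norm.
\end{enumerate}
\end{theorem}
\begin{proof}
Number the boundary curves of $\Omega^0=g^0(\Sigma_{f^0})$ so that the first is the outer one. Fix $a\in\Omega^0$, and a point $a_i$ in the $i$th hole for $i\geq2$. We define $\Phi$ for any $p$-tuple $f$ of smooth curves near $f^0|_{\bS}$. The curves $c_i(s)=g^0(f_i(e^{\ii s}))$ bound a domain near $\Omega^0$. Let $h$ be harmonic on this domain with $h(c_i(s))=\log(\ell_i/|c_i'(s)|)$. There is a unique representation
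\[ h(\eta)=\re F(\eta)+\sum_{i\geq2}\beta_i\log|\eta-a_i|,\qquad F\text{ holomorphic},\quad\im F(a)=0 . \]
Set $\Phi(f)=\bigl(\beta_i,\oint_{c_i}e^Fd\eta\bigr)_{i\geq2}$. Pull the Dirichlet problem back to $\Omega^0$ by a diffeomorphism depending affinely on the curves $c_i$. Since inversion of operators between H\"older spaces is analytic, $h$, $F$ and $\Phi$ depend real-analytically on $f$. At $f^0$ they vanish.

If $f\in\mathcal U$ and $\Phi(f)=0$, then $\eta\mapsto a+\int_a^\eta e^F$ is single-valued. It is $C^1$-close to the identity, hence injective, and it extends across the boundary because the curves and the boundary data are analytic. Its composition with $g^0$ is the required $g_f$. This proves (2).

Under a variation $\dot c_i$ at $f^0$, the variation $\dot h$ has boundary values $-\re(\dot c_i'/c_i')$. For $\dot c_i=\alpha c_i+b(s)c_i'$, with $\alpha$ and $b$ real, these equal $-\alpha-b'(s)$. So $\dot h$ can be any harmonic function which is smooth up to the boundary. The choices $\log|\eta-a_i|$ and $\re(\alpha/(\eta-a_i))$, $\alpha\in\mathbb C$, show that $d\Phi$ is surjective on smooth variations of the curves $f_i^0|_{\bS}$. By density it is surjective on Laurent polynomials $X$.

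The curves $(\mathrm{id}+\epsilon V)\circ f^0$ have the realization $g^0\circ(\mathrm{id}+\epsilon V)^{-1}$, so $\Phi$ vanishes on them. Hence $d\Phi(X)=d\Phi(X^\flat)$. Approximating $X^\flat$ by polynomials gives (1) at $f^0$, and therefore nearby.
\end{proof}

We write $\Omega(f)=g_f(\Sigma_f)$.

\subsection{The generalized Grunsky operator and the eigenvalues}
The Grunsky coefficients of a rigging are defined by
\[ \mathcal G^{ij}(z,w)=-\log\frac{f_i(z)-f_j(w)}{(z-w)^{\delta_{ij}}}=\sum_{m,n\geq0}\gamma^{ij}_{mn}z^mw^n . \]
Up to normalization, those with $m,n\geq1$ are the matrix entries of the generalized Grunsky operator of \cite{Hummel,RSS}. They are unchanged when all the $f_i$ are composed with one M\"obius transformation. In this subsection we assume that every $\mathcal G^{ij}$ lies in $\mathcal A$, as is the case for regular riggings.

Define
\[ (\Gamma y)_i(s)=\frac1{\pi}\sum_j\int_0^{2\pi}\re\mathcal G^{ij}(e^{\ii s},e^{\ii s'})\,y_j(s')\,ds' . \]
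This operator is Hermitian, commutes with complex conjugation of functions, and is compact from $H_-$ to $H_+$. For $n\geq1$,
\begin{equation}\label{eq:column}
 v_{i,n}:=\Gamma e_{i,-n}=\sum_j\sum_{m\geq0}\gamma^{ji}_{mn}e_{j,m}.
\end{equation}
For $\sigma\in(0,\infty]$ let $D(\sigma)$ be the diagonal operator with entries
\[ d_{i,m}(\sigma)=\frac1{|m|}\,\frac{\sigma\ell_i-|m|}{\sigma\ell_i+|m|}\quad(m\neq0),\qquad d_{i,0}(\sigma)=1 . \]
Let $Z(\sigma)$ be diagonal, with entries $1+2/(\sigma\ell_i)$ for $m=0$ and zero otherwise. Put $T(\sigma)=\Pi(\Gamma-Z(\sigma))\Pi$. We will also use these formulas for large complex $\sigma$.

\begin{theorem}\label{th:pencil}
The multiplicity of $\sigma>0$ as an eigenvalue of $f$ is the dimension of the kernel of $D(\sigma)+T(\sigma)$ on $H_-^0$.
\end{theorem}
\begin{proof}
Elements of the kernel decay exponentially, since $T$ takes values in $H_+$. For smooth $y\perp\bm1$, the potential
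\[ P_y(\eta)=-\frac1\pi\sum_j\int_0^{2\pi}\log|\eta-f_j(e^{\ii s})|\,y_j(s)\,ds \]
is continuous on the sphere and harmonic off the curves. Across $\bS$, the inner radial derivative of $P_y\circ f_i$ exceeds the outer one by $2y_i$. The values of $P_y$ on the curves are $Sy$, where $S$ is the sum of $\Gamma$ and the diagonal operator with entries $1/|m|$ for $m\neq0$ and $0$ for $m=0$.

Let $u$ be harmonic on $\Sigma_f$ with smooth boundary values $(u_{i,m})$, and extend it harmonically to the disks. Then $u=P_y+C$ for a unique $y\perp\bm1$ and constant $C$. By the jump relation, \eqref{eq:steklov} says that $2y_{i,m}=(|m|+\sigma\ell_i)u_{i,m}$. Equivalently $Sy+C\bm1=Ey$, where $E$ is diagonal with entries $2/(|m|+\sigma\ell_i)$. So eigenfunctions correspond bijectively to solutions $y\perp\bm1$ of $\Pi(S-E)y=0$. Finally, $\Pi(S-E)=D(\sigma)+T(\sigma)$ on $\bm1^\perp$.
\end{proof}

At $\sigma=\infty$ the operator is $\Pi S$. It is injective on $H^0_-$, because $\langle Sy,y\rangle$ is a positive multiple of the Dirichlet integral of $P_y$. Since $D(\infty)^{-1}T(\infty)$ is compact on $H_-^0$, we may define the bounded Hermitian operator
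\[ Q_\infty=\bigl(1+D(\infty)^{-1}T(\infty)\bigr)^{-1}D(\infty)^{-1}\Pi:H_+\longrightarrow H_- . \]
It inverts $\Pi S$.

Let $G$ be Green's function of $\Sigma_f$, and let $K(\eta,\eta')=-\frac2\pi\partial_\eta\overline\partial_{\eta'}G$ be the Bergman kernel \cite{Bell}. Let $\Psi(\eta)$ be the $p$-tuple of functions $1/(\eta-f_j(e^{\ii s}))$.

\begin{theorem}\label{th:bergman}
If $f$ is regular and $\eta,\eta'\in\mathbb C$ lie outside the sets $f_j(\{|w|\leq q\})$, then
\[ \langle Q_\infty\Psi(\eta),\Psi(\eta')\rangle=\pi K(\eta,\eta'). \]
\end{theorem}
\begin{proof}
We have $2\partial_\eta G=u(\eta')-1/(\eta-\eta')$, where $u$ is the bounded harmonic function on $\Sigma_f$ with boundary values $\Psi(\eta)$. Thus $u=P_y+C$ with $y=Q_\infty\Psi(\eta)$. Differentiating the potential gives $\overline\partial_{\eta'}u=-\langle y,\Psi(\eta')\rangle$.
\end{proof}

\subsection{Non-degenerate riggings}
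For a regular rigging, set
\[ k_i(z,z')=z\overline{z'}\,f_i'(z)\overline{f_i'(z')}\,K(f_i(z),f_i(z')),\qquad \chi_i(\zeta)=k_i(R\zeta,R)\quad(\zeta\in\bS). \]
Write $\chi_i=\chr_i+\ii\chm_i$, where $\chr_i$ and $\chm_i$ have real Fourier coefficients. Explicitly,
\[ \chm_i(\zeta)=\frac{1}{2\ii}\Bigl(\chi_i(\zeta)-\overline{\chi_i(\bar\zeta)}\Bigr). \]

\begin{definition}
A regular rigging is \emph{non-degenerate} if, for every $i$, the function $\chi_i$ has no zeros on $\bS$ and $\chm_i$ has no zeros on $\bS\cap\{\re\zeta\leq0\}$.
\end{definition}

\begin{lemma}\label{le:radius}
Given a rigging, for all $R$ sufficiently close to $1$ it is regular and the $\chi_i$ have no zeros.
\end{lemma}
\begin{proof}
The function $G(f_i(z),f_i(z'))-\log|(1-z\overline{z'})/(z-z')|$ is bounded and harmonic in each variable in a thin annulus outside $\bS$, and vanishes when either variable is on $\bS$. By reflection it is smooth up to $\bS\times\bS$. So $\pi(z\overline{z'}-1)^2k_i(z,z')$ extends continuously to $\bS\times\bS$, with value $1$ on the diagonal. At other points of $\bS\times\bS$, the kernel $k_i$ is a non-zero multiple of the normal derivative of the Poisson kernel, which does not vanish by Hopf's lemma. The claim follows by continuity.
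\end{proof}

\begin{theorem}\label{th:generic}
In Theorem \ref{th:planar}, assume that the functions $\chi_i$ of $f^0$ have no zeros. Then $f^0$ is a limit in $\mathcal Z$ of non-degenerate riggings $f^*$ with $\Phi(f^*)=0$.
\end{theorem}
\begin{proof}
Let $f\in\Phi^{-1}(0)$ be regular, with zero-free $\chi_i$. Fix $i$ and $\zeta\in\bS\setminus\{1\}$, and consider variations of $f$ which are holomorphic near $|z|\leq R$. We claim that $(d\Phi,d\chm_i(\zeta))$ maps them onto $\mathbb R^{3p-3}\times\mathbb C$ if $\zeta\neq-1$, and onto $\mathbb R^{3p-3}\times\mathbb R$ if $\zeta=-1$.

Given $\alpha\in\mathbb C$, choose a polynomial $U$ which vanishes at $R\zeta$ with $R\zeta U'(R\zeta)=\alpha$, and has double zeros at the other points of $\{R,R\zeta,R\bar\zeta\}$. Set
\[ U_M(z)=(z/R\zeta)^MU(z),\qquad \nu_M(z)=U_M(z)-\overline{U_M(1/\bar z)} . \]
The vector field $z\nu_M\partial_z$ is tangent to $\bS$. As $M\to\infty$, $\nu_M\to0$ uniformly on $1\leq|z|\leq q$, and its $1$-jets at $R$, $R\zeta$, $R\bar\zeta$ tend to those of $U$. Let $X_i=z\nu_Mf_i'$, and $X_j=0$ for $j\neq i$. Then $X^\flat\to0$ in $\mathcal Z$, so $d\Phi(X^\flat)\to0$.

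The function $\chi_i$ depends smoothly on the restriction of $f$ to a neighbourhood of $1\leq|z|\leq R$. It is unchanged when all the $f_j$ are composed with a conformal map of $\Sigma_f$. By \eqref{eq:flat}, its derivative in the direction $X^\flat$ therefore equals its derivative in the direction $X$. The latter is a reparametrization of $f_i$ which leaves $\Sigma_f$ fixed. It changes $k_i(z,z')$ at the rate
\[ \bigl(z\nu_M'(z)+\overline{z'\nu_M'(z')}\bigr)k_i(z,z'), \]
plus terms containing a factor $\nu_M(z)$ or $\overline{\nu_M(z')}$. Hence $d\chi_i(\zeta)(X^\flat)\to\alpha\chi_i(\zeta)$, while $d\chi_i(\bar\zeta)(X^\flat)\to0$ if $\zeta\neq-1$. Since $\chi_i(\zeta)\neq0$ and $d\Phi$ is onto, the claim follows.

The case $\zeta=-1$ allows us to arrange $\chm_i(-1)\neq0$ by a small perturbation within $\Phi^{-1}(0)$. Next let $C\subset\bS\setminus\{\pm1\}$ be compact. There is a finite-dimensional space $Y$ of variations on which the claim holds for all $\zeta\in C$. Near $f$, the set $\mathcal N=(f+Y)\cap\Phi^{-1}(0)$ is a manifold. The equation $\chm_i(\zeta)=0$ defines a submanifold of codimension two in the product of $\mathcal N$ and a neighbourhood of $C$ in $\bS$. Its projection to $\mathcal N$ has measure zero. So a small perturbation makes $\chm_i$ zero-free on $C$.

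Each of these conditions survives small perturbations of the same kind. For each $i$ in turn, we apply the first step, and then the second with $C$ the closed left half-circle minus a small open arc about $-1$.
\end{proof}
\section{Spectral map}
\subsection{Asymptotics of the Grunsky coefficients}
Fix a non-degenerate rigging $f^*$ with $\Phi(f^*)=0$. For small $\delta>0$ and a $p$-tuple $x=(x_i)$ of bounded complex sequences, consider the rigging
\begin{equation}\label{eq:family}
 f_i=f_i^*+\varphi_i,\qquad\varphi_i(z)=\delta\sum_{k\geq0}\omega_kx_{i,k}z^k .
\end{equation}
By Theorem \ref{th:planar}(1) and the implicit function theorem, there is an $x^\delta$, bounded independently of $\delta$, such that $x^\delta_{i,k}=1$ for $k>k_0$ and the corresponding rigging satisfies $\Phi=0$.

Define, using the rigging $f^*$ and its kernels,
\[ \kappa_i(\zeta)=\frac{(f_i^*)'(R)}{(f_i^*)'(R\zeta)},\qquad\psi_i(\zeta)=\Psi(f_i^*(R\zeta)),\qquad\lambda_i(\zeta)=K(f_i^*(R\zeta),f_i^*(R)). \]
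These are holomorphic near $\bS$, and $\psi_i$ takes values in $H_+$. Fix $\rho>0$ so small that $\|\kappa_i*x\|\leq1/10$ whenever $\|x\|\leq\rho$. Let $\mathcal B$ be the open ball of radius $\rho$ about $x^\delta$.

\begin{remark}[Notation]
In this section, constants in $O(\cdot)$ are independent of $\delta$, $n$ and $x\in\mathcal B$. The symbol $o(1)$ denotes a quantity which, for each fixed $\delta$, tends to zero uniformly in $x\in\mathcal B$ as $n\to\infty$, or as the lower bound $N$ for $n$ tends to $\infty$. We always choose $\delta$ small first, and $N$ large afterwards.
\end{remark}

\begin{theorem}\label{th:asymptotics}
The series $\mathcal G^{ij}$ are holomorphic $\mathcal A$-valued functions of $x\in\mathcal B$, and differ from those of $f^*$ by $O(\delta)$. Furthermore,
\begin{align}
 \gamma^{ii}_{nn}&=-\frac{\delta\omega_{2n+1}}{(f_i^*)'(R)}\Bigl((\kappa_i*x_i)_{2n+1}+O(\delta)+o(1)\Bigr),\label{eq:diag}\\
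 v_{i,n}&=-\delta\omega_n\Bigl((\psi_i*x_i)_n+O(\delta)+o(1)\Bigr)\qquad\text{in }H_+ .\label{eq:col}
\end{align}
\end{theorem}
\begin{proof}
We have $\mathcal G^{ij}=\mathcal G^{ij}_*-\log(1+W^{ij})$, where the star refers to $f^*$ and
\[ W^{ij}(z,w)=\frac{\varphi_i(z)-\varphi_j(w)}{f_i^*(z)-f_j^*(w)} . \]
By regularity and \eqref{eq:divided}, $W^{ij}$ is a bounded linear function of $x$ with values in $\mathcal A$, of norm $O(\delta)$. This gives the first statement, and $\mathcal G^{ij}=\mathcal G_*^{ij}-W^{ij}+O(\delta^2)$ in $\mathcal A$. The remainder contributes the errors $O(\delta)$ in \eqref{eq:diag} and \eqref{eq:col}, because $\omega_{m+n}\leq R^{-m}\omega_n$ and $q<R$. The coefficients of $\mathcal G_*^{ij}$ are $O(R_1^{-m-n})$ for some $R_1>R$, and contribute $o(1)$. It remains to consider $W^{ij}$.

Write $(z-w)/(f_i^*(z)-f_i^*(w))=\sum h_{kl}z^kw^l$, where $h_{kl}=O(R_1^{-k-l})$. The coefficient of $z^nw^n$ in $W^{ii}$ is
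\[ \delta\sum_{k,l\leq n}h_{kl}\,\omega_{2n+1-k-l}\,x_{i,2n+1-k-l}. \]
Since $\sum h_{kl}z^{k+l}=1/(f_i^*)'(z)$, formula \eqref{eq:diag} follows from \eqref{eq:ratio} and dominated convergence.

For \eqref{eq:col}, regard $(W^{ij}(z,\cdot))_j$ as an $H_+$-valued function of $z$ on $q<|z|<R$. By \eqref{eq:column} we need its coefficient of $z^n$. The function equals $\varphi_i(z)\Psi(f_i^*(z))$ plus a term which is holomorphic on $q<|z|<R_1$. The latter contributes $o(1)$. The coefficient of $z^n$ in the former is $\delta\sum_{r\leq n}\psi_{i,r}R^{-r}\omega_{n-r}x_{i,n-r}$, and we apply \eqref{eq:ratio} again.
\end{proof}

Since $\kappa_i(1)=1$, the bracket in \eqref{eq:diag} is within $1/5$ of $1$ for small $\delta$ and $n\geq N$.

\subsection{Analyticity of the spectrum as a function of $f$}
For $n\geq1$ consider the disks
\[ \Delta_{i,n}=\{\sigma\in\mathbb C:|\sigma\ell_i-n|<n^{-3}\}. \]
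We call $\ell=(\ell_1,\ldots,\ell_p)$ \emph{non-resonant} if only finitely many pairs of these disks intersect. Almost every $\ell$ is non-resonant, by the Borel--Cantelli lemma. Indeed, in a compact set of parameters, those for which $\Delta_{i,n}$ meets another disk have measure $O(n^{-3})$. From now on $\ell$ is non-resonant.

\begin{theorem}\label{th:spectral}
For $\delta$ small and $N$ large, the following hold for all $x\in\mathcal B$.
\begin{enumerate}
\item For $n\geq N$, the disk $\Delta_{i,n}$ contains exactly two eigenvalues $\sigma_{i,n}^-<\sigma_{i,n}^+$ of the rigging \eqref{eq:family}, and both are simple. All other eigenvalues are bounded above, independently of $x$.
\item Put $t_{i,n}^\pm=d_{i,n}(\sigma_{i,n}^\pm)$ and
\[ A_{i,n}=|(f_i^*)'(R)|\,\frac{t_{i,n}^+-t_{i,n}^-}{2\delta\omega_{2n+1}},\qquad B_{i,n}=\frac{t_{i,n}^++t_{i,n}^-}{4\pi\delta^2\omega_n^2}. \]
Then $x\mapsto(A_{i,n},B_{i,n})_{i,\,n\geq N}$ is a real-analytic map from $\mathcal B$ to $\ell^\infty$.
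\item Its derivative at $x^\delta$ differs in operator norm by $O(\delta)+o(1)$ from
\begin{equation}\label{eq:model}
 L\dot x=\bigl(\re(\kappa_i*\dot x_i)_{2n+1},\ \re(\lambda_i*\dot x_i)_n\bigr)_{i,\,n\geq N}.
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
We first reduce to a $2\times2$ matrix. If $\sigma\notin\Delta_{j,m}$, then $|d_{j,\pm m}(\sigma)|^{-1}\leq m(1+2m^4)$. For $\sigma\in\Delta_{i,n}$, let $D'(\sigma)$ be $D(\sigma)^{-1}$ with its entries at $(i,\pm n)$ replaced by zero. For $\sigma$ in none of the disks, let $D'(\sigma)=D(\sigma)^{-1}$. By non-resonance, for large $\sigma$ the entries of $D'(\sigma)$ are bounded by a fixed polynomial in $|m|$. Each of them converges as $\sigma\to\infty$. Therefore $D'(\sigma)\to D(\infty)^{-1}$ in the norm of operators from $H_+$ to $H_-$. It follows that, for large $\sigma$,
\begin{equation}\label{eq:resolvent}
 Q(\sigma):=\bigl(1+D'(\sigma)T(\sigma)\bigr)^{-1}D'(\sigma)\Pi=Q_\infty^*+O(\delta)+o(1),
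\end{equation}
where $Q_\infty^*$ is the operator $Q_\infty$ of the rigging $f^*$. In particular, by Theorem \ref{th:pencil}, every large eigenvalue lies in one of the disks.

Let $\sigma\in\Delta_{i,n}$ be real. Put $t=d_{i,n}(\sigma)$ and $e_\pm=e_{i,\pm n}$. Let $c$ be the component of $y$ in the span of $e_+$ and $e_-$. The rows of $(D+T)y=0$ other than $(i,\pm n)$ say that $y=(1+D'T)^{-1}c$. The two remaining rows then say that $tc+(T-TQT)c$ is orthogonal to $e_\pm$. The operator $T-TQT$ is Hermitian and commutes with conjugation, which interchanges $e_+$ and $e_-$. Also $\langle Te_\pm,e_\pm\rangle=0$ by \eqref{eq:column}. So the multiplicity of $\sigma$ is the nullity of
\[ \begin{pmatrix}t-b&a\\ \bar a&t-b\end{pmatrix},\qquad a=\gamma_{nn}^{ii}-\langle Qv_{i,n},\overline{v_{i,n}}\rangle,\quad b=\langle Qv_{i,n},v_{i,n}\rangle , \]
where $\overline{v_{i,n}}$ is the conjugate tuple of functions. Note that $\omega_n^2=O(n^{-3}\omega_{2n+1})$. By Theorem \ref{th:asymptotics} and \eqref{eq:resolvent},
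\begin{equation}\label{eq:ab}
\begin{split}
 |a|&=\frac{\delta\omega_{2n+1}}{|(f_i^*)'(R)|}\Bigl(|(\kappa_i*x_i)_{2n+1}|+O(\delta)+o(1)\Bigr),\\
 b&=\delta^2\omega_n^2\Bigl(\langle Q_\infty^*(\psi_i*x_i)_n,(\psi_i*x_i)_n\rangle+O(\delta)+o(1)\Bigr).
\end{split}
\end{equation}
Thus $a\neq0$, and the eigenvalues in $\Delta_{i,n}$ are simple and are the solutions of
\begin{equation}\label{eq:fixed}
 t=b\pm|a| .
\end{equation}

Next we complexify. Replace $\bar x$ by an independent variable $\tilde x$ with $\|\tilde x-\overline{x^\delta}\|<\rho$, and allow all $\sigma\in\Delta_{i,n}$. The operator $\Gamma$ is the sum of a holomorphic function of $x$ and one of $\tilde x$. Theorem \ref{th:asymptotics} applies to each, and the proof of \eqref{eq:resolvent} is unchanged. So $a$, $\bar a$ and $b$ extend holomorphically in $(x,\tilde x,\sigma)$. So does $|a|=(a\bar a)^{1/2}$, since after normalization each of the two factors is within $1/4$ of $1$. The estimates \eqref{eq:ab} hold for the extensions.

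We use $t$ in place of $\sigma$ as the variable, by $\sigma\ell_i=n(1+nt)/(1-nt)$. For large $n$, the disk $|t|\leq2n^{-6}$ corresponds to a subset of $\Delta_{i,n}$. The right side of \eqref{eq:fixed} is $O(\omega_{2n})$ throughout $\Delta_{i,n}$. So every solution has $|t|\leq n^{-6}$, and on this disk the right side has Lipschitz constant $O(n^6\omega_{2n})$ by Cauchy's estimate. By the contraction principle, for each sign there is exactly one solution $t^\pm$. It is holomorphic in $(x,\tilde x)$, it is real when $\tilde x=\bar x$, and
\[ t^\pm=(b\pm|a|)\big|_{t=0}+O(n^6\omega_{2n}^2). \]
This proves (1). The last error is $O(R^{-4n})$, which is $\delta^2\omega_n^2\,o(1)$. Hence, uniformly on the complexified ball,
\begin{equation}\label{eq:AB}
\begin{split}
 A_{i,n}&=|(\kappa_i*x_i)_{2n+1}|+O(\delta)+o(1),\\
 2\pi B_{i,n}&=\langle Q_\infty^*(\psi_i*x_i)_n,(\psi_i*x_i)_n\rangle+O(\delta)+o(1).
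\end{split}
\end{equation}
A bounded map into $\ell^\infty$ with holomorphic coordinates is holomorphic, which gives (2).

Since $\rho$ is fixed, Cauchy's estimate allows us to differentiate \eqref{eq:AB} at $x^\delta$ with errors of the same size. At that point, $(\kappa_i*x_i^\delta)_{2n+1}=1+o(1)$ and $(\psi_i*x_i^\delta)_n=\psi_i(1)+o(1)$. By Theorem \ref{th:bergman}, $\langle Q_\infty^*\psi_i(\zeta),\psi_i(1)\rangle=\pi\lambda_i(\zeta)$. This gives (3).
\end{proof}

\subsection{Construction of isospectral families}
Non-degeneracy is needed in the following lemma.

\begin{lemma}\label{le:inverse}
The operator $L$ of \eqref{eq:model} has the following properties.
\begin{enumerate}
\item There is a real-linear operator $J_N$, bounded independently of $N$, whose values are supported in $k\geq N/2$, and such that $LJ_N=1+o(1)$.
\item There is an infinite-dimensional real subspace of sequences supported in $k\geq N$ on which $L$ has norm $O(1/N)$.
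\end{enumerate}
\end{lemma}
\begin{proof}
The operator acts on each component separately, so we drop the index $i$. We first solve $L\dot x=(A,B)$ for sequences indexed by all of $\mathbb Z$. Since $\kappa$ has no zeros on $\bS$, we may take $\nu_k=(\kappa*\dot x)_{k+1}$ as the unknown. The function $\zeta\lambda(\zeta)/\kappa(\zeta)$ is a positive constant multiple of $\chi(\zeta)$. After rescaling $B$, the equations become
\[ \re\nu_{2n}=A_n,\qquad \chr*\re\nu-\chm*\im\nu=B . \]
The first prescribes the even entries of $\re\nu$. Moving their contribution to the right, it remains to solve
\begin{equation}\label{eq:reduced}
 \chr*\xi-\chm*\mu=B'
\end{equation}
for a given bounded real sequence $B'$, with $\xi$ supported on the odd integers.

The zeros of $\chm$ lie in $\re\zeta>0$, and $\chr$ does not vanish at them. Choose a smooth function $\vartheta$ on $\bS$ which equals $1$ near these zeros and is supported in $\{\re\zeta>0,\ \chr\neq0\}$. Put
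\[ u=(\vartheta/\chr)*B',\qquad \tilde u_k=(-1)^ku_k,\qquad \xi=u-\tilde u . \]
Then $\xi$ is supported on the odd integers, and
\[ B'':=B'-\chr*\xi=(1-\vartheta)*B'+\chr*\tilde u . \]
The compact set $\operatorname{supp}(1-\vartheta)\cup(-\operatorname{supp}\vartheta)$ contains no zero of $\chm$. Choose a smooth $\vartheta_1$ which equals $1$ on this set and vanishes near the zeros of $\chm$. Then $\vartheta_1*B''=B''$, so $\mu=-(\vartheta_1/\chm)*B''$ solves \eqref{eq:reduced}. Since $\chr$ and $\chm$ have real Fourier coefficients, we may replace $\xi$ and $\mu$ by their real parts.

This right inverse is built from convolutions with summable sequences, pointwise operations, and the placement of $A_n$ at the index $2n$. For data of norm one supported in $n\geq N$, the entries of the solution with $k<N/2$ are therefore $o(1)$. Discarding them defines $J_N$ and proves (1).

For (2), take infinitely many real tent-shaped sequences of height $1$ and slopes $\pm1/N$, with disjoint supports in $k\geq N$. If $\tau$ is in their real span, then $|\tau_k-\tau_{k-r}|\leq|r|\,\|\tau\|/N$. Hence $(\kappa*\tau)_k=\kappa(1)\tau_k+O(\|\tau\|/N)$, and likewise for $\lambda$. As $\kappa(1)$ and $\lambda(1)$ are real, $L(\ii\tau)=O(\|\tau\|/N)$.
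\end{proof}

We can now state and prove the main result. Two domains are \emph{congruent} if some Euclidean isometry, possibly reversing orientation, takes one to the other.

\begin{theorem}\label{th:main}
Let $\Omega$ be a bounded plane domain with $C^\infty$ boundary, and let $\mathcal V$ be a $C^\infty$ neighbourhood of $\Omega$. There is a family of domains $\Omega_t\in\mathcal V$, parametrized by an open ball in an infinite-dimensional real Banach space, such that:
\begin{enumerate}
\item Each $\Omega_t$ has real-analytic boundary, and the boundary curves depend real-analytically on $t$ in every $C^k$ norm.
\item All the $\Omega_t$ have the same Steklov spectrum, counted with multiplicity.
\item If $t\neq t'$, then $\Omega_t$ and $\Omega_{t'}$ are not congruent.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\Omega^0$ in the interior of $\mathcal V$, with analytic boundary and no non-trivial isometry. These properties survive small independent dilations of the boundary curves, so we may assume that the lengths $2\pi\ell_i$ are non-resonant. Write $\Omega^0=g^0(\Sigma_{f^0})$. Choose $R$ by Lemma \ref{le:radius}, any $q\in(1,R)$, and $\Phi$ by Theorem \ref{th:planar}. Choose $f^*$ close to $f^0$ by Theorem \ref{th:generic}. For small $\delta$, every rigging \eqref{eq:family} with $x\in\mathcal B$ and $\Phi(f)=0$ then has $\Omega(f)\in\mathcal V$.

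We first fix the large eigenvalues. Consider the real-analytic map
\[ \Theta:\mathcal B\longrightarrow\mathbb R^{3p-3}\times\ell^\infty,\qquad\Theta(x)=\bigl(\delta^{-1}\Phi(f),\,(A_{i,n},B_{i,n})_{i,\,n\geq N}\bigr). \]
On sequences supported in $k\leq k_0$, the derivative of its first component at $x^\delta$ has a right inverse bounded independently of $\delta$, and $L$ has norm $o(1)$. On sequences supported in $k\geq N/2$, the derivative of the first component has norm $O((q/R)^{N/2})$, because $\Phi$ is analytic on $\mathcal Z$. Theorem \ref{th:spectral}(3) and Lemma \ref{le:inverse}(1) thus provide a uniformly bounded operator $J'$ with
\[ d\Theta(x^\delta)J'=1+O(\delta)+o(1). \]
So for small $\delta$ and large $N$, the derivative $d\Theta(x^\delta)$ has a uniformly bounded right inverse $J$. On the subspace of Lemma \ref{le:inverse}(2), $J\,d\Theta(x^\delta)$ has norm $O(\delta)+o(1)$, which we may assume is less than one. Then $1-J\,d\Theta(x^\delta)$ maps that subspace injectively into the kernel of $d\Theta(x^\delta)$.

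Fix such $\delta$ and $N$. By the implicit function theorem, the level set $\mathcal M$ of $\Theta$ through $x^\delta$ is, near $x^\delta$, an infinite-dimensional real-analytic Banach manifold. On $\mathcal M$ we have $\Phi=0$, and all the eigenvalues $\sigma_{i,n}^\pm$ with $n\geq N$ are constant.

We next fix the remaining eigenvalues. By Theorem \ref{th:spectral}(1), they lie below some number $\sigma_*$, which we choose not to be an eigenvalue at $x^\delta$. The Dirichlet-to-Neumann operators of \eqref{eq:steklov}, pulled back to the circles, form an analytic family of self-adjoint operators with a fixed domain and compact resolvent. Hence, near $x^\delta$, the number $M$ of eigenvalues below $\sigma_*$ is constant, and their first $M$ power sums are real-analytic \cite[Chapter VII]{Kato}.

Let $E:\mathcal M\to\mathbb R^M\times\mathbb C^3$ consist of these power sums and the $2$-jet of $f_1$ at $0$. In a small neighbourhood of $x^\delta$ in $\mathcal M$, choose a point at which the rank of $dE$ is largest. The rank is constant near this point, so the level set of $E$ through it is locally a real-analytic submanifold of finite codimension. Let $\Omega_t=\Omega(f)$, where $f$ ranges over a coordinate ball in this submanifold. Then (1) and (2) hold.

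Finally, suppose that $\Omega(f)$ and $\Omega(\tilde f)$ are congruent members of the family. Since $\Omega^0$ has no non-trivial isometry, the congruence is as close to the identity as we wish, provided that $f^*$ was chosen close enough to $f^0$ and $\delta$ small enough. So it preserves orientation, and it matches the constant-speed parametrizations of the $i$th boundary curves up to a rotation by an angle $\tau_i$ with $|\tau_i|<\pi/8$. The induced conformal map from $\Sigma_f$ to $\Sigma_{\tilde f}$ therefore extends over the disks to a M\"obius transformation $\mathsf M$, with
\[ \mathsf M(f_i(z))=\tilde f_i(e^{\ii\tau_i}z). \]
Thus $\gamma_{nn}^{ii}(f)=e^{2\ii n\tau_i}\gamma^{ii}_{nn}(\tilde f)$. By \eqref{eq:diag}, the argument of $e^{2\ii n\tau_i}$ lies in $(-\pi/4,\pi/4)$ for all $n\geq N$, which forces $\tau_i=0$. Since $f_1$ and $\tilde f_1$ have the same $2$-jet at $0$, $\mathsf M$ is the identity. Hence $f=\tilde f$, which proves (3).
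\end{proof}

\begin{remark}
Positivity of the boundary curvature is an open condition. Taking $\Omega$ to be the disk, we obtain isospectral families of strictly convex analytic domains arbitrarily close to it. By adding components to $E$, one can also keep constant the area, or any finite number of real-analytic functionals of the domain.
\end{remark}

\begin{remark}
The theorem cannot be strengthened to say that every domain lies in such a family, since the disk is determined by its spectrum. For the disk, $k_1(z,z')=z\overline{z'}/\bigl(\pi(z\overline{z'}-1)^2\bigr)$, so $\chm_1$ vanishes identically. We do not know whether a generic smooth domain admits an isospectral deformation.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bell} S. R. Bell, \emph{The Cauchy transform, potential theory and conformal mapping}, 2nd ed., CRC Press, 2016.

\bibitem{CGGS} B. Colbois, A. Girouard, C. Gordon and D. Sher, Some recent developments on the Steklov eigenvalue problem, \emph{Rev. Mat. Complut.} \textbf{37} (2024).

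\bibitem{Edward} J. Edward, An inverse spectral result for the Neumann operator on planar domains, \emph{J. Funct. Anal.} \textbf{111} (1993).

\bibitem{GPPS} A. Girouard, L. Parnovski, I. Polterovich and D. Sher, The Steklov spectrum of surfaces: asymptotics and invariants, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{157} (2014).

\bibitem{GP} A. Girouard and I. Polterovich, Spectral geometry of the Steklov problem, \emph{J. Spectr. Theory} \textbf{7} (2017).

\bibitem{GHW} C. Gordon, P. Herbrich and D. Webb, Steklov and Robin isospectral manifolds, \emph{J. Spectr. Theory} \textbf{11} (2021).

\bibitem{Hummel} J. A. Hummel, Inequalities of Grunsky type for Aharonov pairs, \emph{J. Analyse Math.} \textbf{25} (1972).

\bibitem{JS1} A. Jollivet and V. Sharafutdinov, On an inverse problem for the Steklov spectrum of a Riemannian surface, \emph{Contemp. Math.} \textbf{615} (2014).

\bibitem{JS2} A. Jollivet and V. Sharafutdinov, Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains, \emph{J. Funct. Anal.} \textbf{275} (2018).

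\bibitem{KM} T. Kappeler and B. Mityagin, Estimates for periodic and Dirichlet eigenvalues of the Schr\"odinger operator, \emph{SIAM J. Math. Anal.} \textbf{33} (2001).

\bibitem{Kato} T. Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{LU} M. Lassas and G. Uhlmann, On determining a Riemannian manifold from the Dirichlet-to-Neumann map, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{34} (2001).

\bibitem{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse spectral theory}, Academic Press, 1987.

\bibitem{RSS} D. Radnell, E. Schippers and W. Staubach, A model of the Teichm\"uller space of genus-zero bordered surfaces by period maps, arXiv preprint, October 2017.

\bibitem{Weinstock} R. Weinstock, Inequalities for a classical eigenvalue problem, \emph{J. Rational Mech. Anal.} \textbf{3} (1954).

\end{thebibliography}
\end{document}
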